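\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{notationassumptions}[theorem]{Notation and Assumptions}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calS}{{\mathcal S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Prox}{\mathrm{Prox}}
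\newcommand{\Ell}{\mathrm{Ell}}

\begin{document}
\title{On definitions of arithmetic in cocompact lattices of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an irreducible cocompact lattice in a product of adjoint simple groups over local fields of positive characteristic, of total rank at least two. We prove the following.\\
1. The group $\Gamma$ is bi-interpretable with the ring $\Z$. This settles the function field version of a conjecture of Avni and Meiri for all cocompact lattices of higher rank.\\
2. The first-order theory of $\Gamma$ is undecidable, and one sentence characterizes $\Gamma$ among finitely generated groups.\\
3. Modulo the center, the same is true of every higher rank $\calS$-arithmetic subgroup of the norm one group of a central division algebra over a global function field. No form of the congruence subgroup property is assumed.
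\end{abstract}

\maketitle

\section{Introduction}

Z. Sela, and independently O. Kharlampovich and A. Myasnikov, proved that all non-abelian free groups have the same first-order theory (see \cite{Sela} and \cite{KM}). Free groups are lattices in simple groups of rank one. Lattices of higher rank are rigid in many other senses, and one expects first-order logic to see much more of them.

This expectation was confirmed for non-cocompact lattices of characteristic zero by N. Avni, A. Lubotzky and C. Meiri in \cite{ALM}. They showed that such a lattice is \emph{first-order rigid}: any finitely generated group with the same theory is isomorphic to it. In Remark 1.6 of that paper they singled out two remaining cases, positive characteristic and cocompact lattices.

Avni and Meiri then obtained a much stronger conclusion in \cite{AM}. They proved that a centerless higher rank congruence group over a number field is bi-interpretable with the ring $\Z$, provided it is non-cocompact or belongs to a class of orthogonal groups in at least nine variables. They also conjectured that an irreducible lattice is bi-interpretable with $\Z$ exactly when the rank is at least two (see \cite[Conjecture 1.3]{AM}, where the ground field is a number field).

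Some results are available in every characteristic. For Chevalley groups of rank at least two, bi-interpretability with the ground ring was established in wide generality by D. Segal and K. Tent in \cite{ST} and by E. Bunina and P. Gvozdevsky in \cite{BG}. E. Voronetsky interpreted the ground ring in reductive groups of isotropic rank at least two (see \cite{Vor}). These arguments find the ring inside a root subgroup, and a cocompact lattice has no root subgroups.

In this paper we treat the lattices which are both cocompact and of positive characteristic.

\begin{theorem*}
Let $k_1,\ldots,k_s$ be local fields of positive characteristic, and let $\bG_i$ be a connected, adjoint, absolutely simple, isotropic $k_i$-group. Assume $\sum_i \operatorname{rank}_{k_i}\bG_i\geq 2$. Then every irreducible cocompact lattice $\Gamma$ in $\prod_i\bG_i(k_i)$ is bi-interpretable (with parameters) with the ring $\Z$. (See Theorem \ref{thm:main}.)
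\end{theorem*}

\begin{corollary*}
The first-order theory of such a group $\Gamma$ is undecidable. Every finitely generated subgroup of $\Gamma$ is definable. There is a sentence whose only finitely generated model, up to isomorphism, is $\Gamma$. (See Corollary \ref{cor:logic}.)
\end{corollary*}

\begin{corollary*}
Let $\mathbf H$ be a simply connected, absolutely almost simple, anisotropic group over a global function field, and let $\calS$ be a finite set of places at which the ranks of $\mathbf H$ add up to at least two. Then the quotient of any $\calS$-arithmetic subgroup of $\mathbf H$ by its center is bi-interpretable with $\Z$. (See Corollary \ref{cor:arith}.)
\end{corollary*}

The theorem applies, for example, to the $\tilde A_n$-groups of D. Cartwright and T. Steger with $n\geq2$ (see \cite{CS}) and to the quaternionic lattices of J. Stix and A. Vdovina acting on products of two trees (see \cite{SV}). Torsion is allowed, and no characteristic is excluded.

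\section{Relation to the Work of Avni and Meiri and a Plan of the Argument}

\subsection{What Is Different Here}
The proof in \cite{AM} begins with a uniform definition of the congruence subgroups. For orthogonal groups it rests on an effective version of a theorem from M. Kneser's work on the congruence subgroup problem. Cocompact lattices of higher rank in positive characteristic come from anisotropic groups of type $A$, such as $\mathrm{SL}_1(D)$ for a division algebra $D$, and Kneser's method does not apply to these groups. We make no use of congruence subgroups. Instead we define a part of the geometry of the Bruhat--Tits building inside $\Gamma$.

Our formulas use parameters and depend on $\Gamma$. We do not treat non-cocompact lattices, and we make no claim about the existential theory of $\Gamma$.

\subsection{The Three Steps}
\subsubsection{Using centralizers to detect walls}
Let $r$ be the total rank. An element translating an apartment in a regular direction commutes with a copy of $\Z^r$, and many singular elements do not. A formula can tell the two kinds apart. If the Cartan projection of $x$ is close to a wall of the Weyl chamber, then a suitable fixed multiplier turns $x$ into an element of the second kind. If it is far from the wall, we can arrange for the product to be regular. In this way we define, up to a bounded error, the set of elements whose Cartan projection is close to a given wall (see Proposition \ref{prop:wall}). The use of finitely many multipliers to produce proximal elements goes back to H. Abels, G. Margulis and G. Soifer (see \cite{AMS}).

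\subsubsection{Using walls to compare lengths}
We next consider elements moving the base point in one fixed singular direction. For two such elements we define, again up to a bounded error, equality of the distances moved (see Proposition \ref{prop:length}).

\subsubsection{Using geodesics to store sequences}
Finally we string the terms of a finite sequence along one geodesic, separating them by a fixed element which cannot be confused with its neighbors. This adapts W. V. Quine's coding of sequences by concatenation (see \cite{Quine}). The separating element removes the bounded errors, so that the terms are recovered exactly (see Propositions \ref{prop:arith} and \ref{prop:code}).

\section{Some Geometry of Buildings}

\subsection{The Group, the Lattice and the Building}
\begin{notationassumptions}\label{not:main}
The conventions below remain in force until Corollary \ref{cor:logic}.
\begin{itemize}
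\item Let $k_i,\bG_i$ be as in the introduction, $G_i=\bG_i(k_i)$, $G=\prod_{i=1}^s G_i$, and let $r\geq 2$ be the sum of the ranks.
\item Let $G_i^+\subseteq G_i$ be generated by the root subgroups, and let $G^+=\prod_i G_i^+$.
\item Let $\Gamma\subset G$ be discrete and cocompact. Assume it is irreducible, i.e. no subgroup of finite index is the product of its intersections with two complementary proper subproducts of $G$. Let $\Gamma^+=\Gamma\cap G^+$, and let $C(g)$ be the centralizer of $g$ in $\Gamma$.
\item Let $X=\prod_i X_i$ be the Bruhat--Tits building of $G$. Let $\calA$ be an apartment and $o=(o_1,\ldots,o_s)\in\calA$ a special vertex. We identify $\calA$ with a Euclidean space $V=\bigoplus_i V_i$ with origin $o$.
\item Let $S$ be the maximal split torus attached to $\calA$ and $Z$ its centralizer in $G$. An element $z\in Z$ translates $\calA$ by a vector $\tau(z)$. A character $\chi$ of $S$ is viewed as a linear form on $V$, with $\chi(\tau(z))=\log|\chi(z)|$ for $z\in S$.
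\item Let $\Delta$ be a set of simple roots, $V^+$ the closed Weyl chamber, and $W$ the Weyl group.
\item Let $K$ be the stabilizer of $o$ in $G$, and let $K^+=K\cap G^+$.
\item For $p,q\in X$ let $\mu(p,q)\in V^+$ be the vector distance, so that $(p,q)$ is carried by an element of $G$ to a pair in $\calA$ with difference $\mu(p,q)$. For $g\in G$ let $\mu(g)=\mu(o,go)$.
\item ``Definable'' means first-order definable in the group $\Gamma$, with parameters.
\end{itemize}
\end{notationassumptions}

We use the following standard facts.
\begin{enumerate}
\item[(F1)] (\cite[I.1.5, I.2.3, I.2.5, II.6.7]{Mar}.) The group $G_i^+$ is closed and normal in $G_i$ and is abstractly simple. Its non-empty open subsets are Zariski dense in $\bG_i$. The group $G/G^+$ is abelian of finite exponent. For every $i$, the closure of $\Gamma G_i^+$ contains $G^+$.
\item[(F2)] (\cite[\S\S1--3]{Tits}, \cite[\S4]{KL}.) The space $X$ is a proper CAT(0) complex of dimension $r$. Its $r$-dimensional flats are the apartments, they are permuted transitively by $G$, and any two cells lie in an apartment. The union of the lines parallel to a line of regular direction is an apartment. The stabilizer of $\calA$ acts with linear parts in $W$, and $Z$ is the subgroup acting by translations. The map $\tau$ is proper, and $\tau(S)$ has finite index in the lattice $\tau(Z)$.
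\item[(F3)] (\cite[\S\S3.1, 3.3]{Tits}.) Every element of $W$ is induced by an element of $K^+$. Every $g\in G$ can be written as $kzk'$ with $k,k'\in K^+$, $z\in Z$ and $\tau(z)=\mu(g)$. The group $K$ is generated by elements each of which fixes pointwise a half-apartment $\{\beta\geq0\}$ or $\{\beta\leq 0\}$ with $\beta\in\Delta$.
\item[(F4)] (\cite[II.6, II.7.1, III.$\Gamma$.1]{BH}, \cite[Theorem 3.2]{Ruane}.) The group $\Gamma$ is finitely presented and has finitely many conjugacy classes of finite subgroups. An element $g\in\Gamma$ of infinite order has an axis, and $C(g)$ acts cocompactly on the union of its axes. The minimal set of a subgroup $\Z^n\subseteq\Gamma$ splits as $Y\times\R^n$, with $\Z^n$ acting trivially on $Y$ and by a lattice of translations on $\R^n$.
\end{enumerate}

Since $\Gamma$ is finitely generated, $\Gamma^+$ has finite index in $\Gamma$ by (F1), and so it is cocompact in $G^+$. By Malcev's theorem on linear groups, $\Gamma$ is residually finite. By (F4) we can therefore fix a torsion-free normal subgroup $\Gamma_0$ of $\Gamma$, contained in $\Gamma^+$ and of finite index $d$ in $\Gamma$.

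\begin{lemma}\label{le:mix}
\begin{enumerate}
\item For every $i$, the group $\Gamma^+G_i^+$ is dense in $G^+$.
\item The projection $\Gamma\to G_1$ is injective.
\item Let $t\in G^+$ satisfy $t^n\to\infty$, and let $O,O'\subseteq G^+$ be open and non-empty. Then $\Gamma\cap Ot^nO'\neq\emptyset$ for all sufficiently large $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (F1) the closure of $\Gamma^+G_i^+$ has finite index in $G^+$, which is a product of infinite simple groups. This proves (1). The kernel in (2) is a discrete subgroup of $\prod_{i\geq2}G_i$, normalized by $\prod_{i\geq2}G_i^+$ in view of (1). Each of its elements therefore commutes with an open subgroup of $\prod_{i\geq2}G_i^+$, and is trivial by Zariski density. Finally, by (1) each $G_i^+$ acts ergodically on $\Gamma^+\backslash G^+$. By the Howe--Moore theorem \cite{HM} the action of $G^+$ on this space is mixing, and this gives (3).
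\end{proof}

\begin{lemma}\label{le:lip}
For every linear form $\ell$ on $V$ and all $p,q,q'\in X$, both
\[
|\ell(\mu(p,q'))-\ell(\mu(p,q))|\quad\mbox{and}\quad|\ell(\mu(q',p))-\ell(\mu(q,p))|
\]
are at most $\max_{w\in W}|\ell(w\mu(q,q'))|$. In particular $\mu$ is $1$-Lipschitz in each variable.
\end{lemma}
\begin{proof}
Let $c:[0,1]\to X$ be the geodesic from $q$ to $q'$. It is covered by finitely many cells, each lying in an apartment together with $p$. Hence $t\mapsto\mu(p,c(t))$ is continuous and piecewise affine, with derivative in $W\mu(q,q')$. The same holds for $\mu(c(t),p)$, with derivative in $-W\mu(q,q')$.
\end{proof}

\begin{lemma}\label{le:thin}
Let $0\neq v\in V^+$ and $C\geq0$. There is a constant $C'$ with the following property. If $0\leq i\leq n$ and $p,q\in X$ satisfy
\[
\mu(o,p)=nv,\qquad \|\mu(o,q)-iv\|\leq C,\qquad \dist(q,p)\leq (n-i)\|v\|+C,
\]
then $q$ is within $C'$ of the point of $[o,p]$ at distance $i\|v\|$ from $o$.
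\end{lemma}
\begin{proof}
After moving $q$ by at most $C$ and doubling $C$, we may assume $\mu(o,q)=iv$. Let $p'$ be the last common point of $[o,p]$ and $[o,q]$, and let $l=\dist(p',q)$. Then $\dist(p',p)=l+(n-i)\|v\|$, and it is enough to bound $l$. Suppose $l>0$. The germs of $[p',p]$ and $[p',q]$ at $p'$ lie in one apartment and are distinct. So the angle between them is at least the smallest angle $\varepsilon$ between distinct vectors of $Wv$. The CAT(0) law of cosines gives $\dist(q,p)\geq\dist(p',p)-l\cos\varepsilon$. Thus $l(1-\cos\varepsilon)\leq C$.
\end{proof}

\subsection{Proximal Representations}
Let $\beta\in\Delta$ be a root of $\bG_i$. By \cite[Th\'eor\`eme 7.2]{TitsRep} there is an absolutely irreducible representation $\rho_\beta$ of $\bG_i$ on a $k_i$-space $E_\beta$, whose highest $S$-weight $\chi_\beta$ is non-zero, is orthogonal to the other simple roots, and has a one-dimensional weight space $L_\beta$. We view $\rho_\beta$ as a representation of $G$. The orbit $\calF_\beta=GL_\beta\subseteq\PP(E_\beta)$ is compact.

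Every weight has the form $\chi_\beta-\sum_{\gamma\in\Delta} n_\gamma\gamma$ with $n_\gamma\geq0$. No weight is longer than $\chi_\beta$, so $n_\beta>0$ for every weight other than $\chi_\beta$. The reflection of $\chi_\beta$ in $\beta$ is a weight of the form $\chi_\beta-j\beta$ with $j\geq1$. Since $Z/S$ is compact, $z\in Z$ acts on the weight space of $\chi$ as a scalar of absolute value comparable to $e^{\chi(\tau(z))}$ times an operator from a fixed compact set of invertible operators. Applying this to powers of $z$, we see that its eigenvalues on that space have absolute value exactly $e^{\chi(\tau(z))}$. Together with (F3), these remarks give the next lemma.

\begin{lemma}\label{le:rankone}
Let $g_n\in G$ and suppose $[\rho_\beta(g_n)]\to[T]$ in $\PP(\End E_\beta)$. Then $T$ has rank one if and only if $\beta(\mu(g_n))\to\infty$.
\end{lemma}

\begin{lemma}\label{le:faithful}
Let $\beta\in\Delta$ be a root of $\bG_1$ and let $1\neq h\in\Gamma$. Then the condition $hgL_\beta=gL_\beta$ defines a proper Zariski closed subset of $\bG_1$. In particular $h$ moves a point of $\calF_\beta$.
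\end{lemma}
\begin{proof}
Otherwise the first coordinate of $h$ lies in every conjugate of a proper subgroup of the simple group $\bG_1(\bar k_1)$. It is then trivial, contradicting Lemma \ref{le:mix}(2).
\end{proof}

\section{Using Centralizers to Define Distance to a Wall}

\begin{notation}
\begin{itemize}
\item Let $\Omega=\prod_{\beta\in\Delta}\PP(\End E_\beta)$. This is a compact space on which $G$ acts by left multiplication. We use the same letter for $g\in G$ and for its image $([\rho_\beta(g)])_\beta$.
\item Let $\Prox\subseteq\Omega$ consist of the points all of whose coordinates are proximal, i.e. have a non-zero eigenvalue of algebraic multiplicity one exceeding all the others in absolute value.
\item For $\alpha\in\Delta$, let $\Ell_\alpha\subseteq\Omega$ consist of the points whose $\alpha$-coordinate $[T]$ has the following property: no line in $\calF_\alpha$ is an eigenline of $T$ for an eigenvalue of maximal absolute value.
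\end{itemize}
\end{notation}
Both sets are open, by continuity of eigenvalues and compactness of $\calF_\alpha$. Both are invariant under conjugation by $G$.

\subsection{The Rank of a Centralizer}
\begin{lemma}\label{le:regular}
The set $\Gamma\cap\Prox$ is not empty. If $g$ belongs to it, then $C(g)$ preserves an apartment and acts on it by a lattice of translations, with finite kernel.
\end{lemma}
\begin{proof}
Take $t\in S\cap G^+$ with $\beta(\tau(t))>0$ for all $\beta\in\Delta$. Then $t^n$ converges to a point of $\Prox$. By Lemma \ref{le:mix}(3) this point is a limit of elements of $\Gamma$.

Now let $g\in\Gamma\cap\Prox$. By Lemma \ref{le:rankone} we have $\beta(\mu(g^n))\to\infty$ for every $\beta$. So $g$ has an axis. If $p$ is on the axis and $v=\mu(p,gp)$, then $\mu(g^n)=nv+O(1)$, and hence $v$ is regular. By (F2) the lines parallel to the axis fill an apartment. The group $C(g)$ preserves this apartment and a regular direction in it, so it acts by translations. The action is proper, and it is cocompact by (F4).
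\end{proof}

\begin{lemma}\label{le:test}
There is a definable set $R\subseteq\Gamma$ which contains $\Gamma\cap\Prox$ and is disjoint from every $\Ell_\alpha$.
\end{lemma}
\begin{proof}
Fix a prime $l$ not dividing $d$. Let $R$ be the set of $g$ for which there exist pairwise commuting $y_1,\ldots,y_r\in C(g)$ such that no product $y_1^{e_1}\cdots y_r^{e_r}$, with $0\leq e_j<l$ not all zero, is the $l$-th power of an element of $C(g)$.

Let $g\in\Gamma\cap\Prox$. Choose $c_1,\ldots,c_r\in C(g)$ inducing a basis of the lattice of translations in Lemma \ref{le:regular}, and put $y_j=c_j^d\in\Gamma_0$. Their commutators lie in $\Gamma_0$ and have finite order, so they are trivial. None of the products above induces a translation divisible by $l$ in the lattice. Hence $g\in R$.

Let $g\in R$. The abelian group generated by $y_1,\ldots,y_r$ maps onto $(\Z/l)^r$, and its torsion is killed by $d$. So $g$ commutes with a subgroup isomorphic to $\Z^r$. As $\dim X=r$, the minimal set of this subgroup is a single apartment. The element $g$ preserves it and commutes with a lattice of translations, so $g$ acts on it as a translation. Thus $g$ is conjugate to some $z\in Z$ with $\tau(z)\in V^+$. The eigenvalue of $z$ on $L_\alpha$ has maximal absolute value, and therefore $g\notin\Ell_\alpha$.
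\end{proof}

\subsection{Choosing the Multipliers}
Fix $\alpha\in\Delta$. Let $E'\subseteq E_\alpha$ be the sum of the weight spaces for the weights $\chi_\alpha-j\alpha$, $j\geq0$. Let $M^+$ be generated by the root groups $U_\alpha$ and $U_{-\alpha}$, where $U_{\pm\alpha}$ contains $U_{\pm2\alpha}$ if $2\alpha$ is a root. The Levi subgroup $M=M^+Z$ has semisimple rank one and preserves $E'$.

\begin{lemma}\label{le:derange}
For every $z\in Z$, some element of $M^+z$ fixes no point of $\calF_\alpha\cap\PP(E')$.
\end{lemma}
\begin{proof}
A line in the Bruhat cell of $\calF_\alpha$ indexed by $w$ has a non-zero component of weight $w\chi_\alpha$. If the line lies in $E'$, then $w\chi_\alpha$ is either $\chi_\alpha$ or its reflection in $\alpha$. Hence $\calF_\alpha\cap\PP(E')=ML_\alpha\cong M/ZU_\alpha$. This is the set of ends of the Bruhat--Tits tree of $M$. The group $M^+$ preserves the two types of vertices of the tree and is transitive on edges. The stabilizer of a vertex in $M^+$ is $2$-transitive on its neighbors.

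If $z$ exchanges the types, then an element of $M^+z$ inverts an edge and so fixes no end. Otherwise consider the elements of $M^+z$ fixing a given vertex. On the neighbors they induce a coset of a finite $2$-transitive group. The average number of fixed points in such a coset is one, and some member has at least two. So some member fixes no neighbor, and consequently no end.
\end{proof}

\begin{lemma}\label{le:separate}
Let $\bar x\in\Omega$ be a limit of elements $x_n\in G$ with $\alpha(\mu(x_n))$ bounded. Let $\bar y\in\Omega$ have $\alpha$-coordinate of rank one. Then $f\bar x\in\Ell_\alpha$ and $f\bar y\in\Prox$ for some $f\in\Gamma$.
\end{lemma}
\begin{proof}
Choose $t\in S\cap G^+$ in the kernel of the character $\alpha$, with $\beta(\tau(t))>0$ for all other $\beta\in\Delta$. Since $r\geq 2$, we have $t^n\to\infty$. Further, $\chi_\beta(t)^{-n}\rho_\beta(t^n)$ converges to a projection $\pi_\beta$. Its image is $L_\beta$ for $\beta\neq\alpha$ and $E'$ for $\beta=\alpha$, and its kernel is the sum of the remaining weight spaces.

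Write $\rho=\rho_\alpha$, and let $[T]$ be the $\alpha$-coordinate of $\bar x$. Let $O$ be the open set of pairs $(g,g')\in G^+\times G^+$ such that $\rho(g)\pi_\alpha\rho(g')T$ is non-zero and has the property defining $\Ell_\alpha$. We claim that $O\neq\emptyset$.

Write $x_n=k_nz_nk_n'$ as in (F3). Since $\alpha(\tau(z_n))$ is bounded, $z_n=z_n'z_n''$, where $z_n'\in S$ lies in the kernel of $\alpha$ and $z_n''\in Z$ is bounded. After passing to a subsequence, $k_n\to k$, $k_n'\to k'$ and $z_n''\to z$. The element $z_n'$ acts on $E'$ by a scalar whose absolute value is comparable to $\|\rho(z_n)\|$. Hence, after scaling $T$,
\[
\pi_\alpha\rho(k^{-1})T=\rho(z)\pi_\alpha\rho(k').
\]
Choose $m\in M^+$ so that $mz$ is as in Lemma \ref{le:derange}. For $(g,g')=(k'^{-1}m,k^{-1})$ our operator is conjugate by $k'$ to $\rho(mz)\pi_\alpha$. The latter has a non-zero eigenvalue, and its eigenlines for non-zero eigenvalues are lines in $E'$ fixed by $mz$. None of them is in $\calF_\alpha$. This proves the claim.

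Let $\bar y=([Y_\beta])_\beta$. As $\rho_\beta$ is absolutely irreducible, the regular function
\[
(g,g')\mapsto\tr\big(\rho_\beta(g)\pi_\beta\rho_\beta(g')Y_\beta\big)
\]
is not identically zero. By Zariski density, applied in each factor, we can choose $(g,g')\in O$ at which none of these functions vanishes. The operators under the trace have rank at most one, because $Y_\alpha$ and the $\pi_\beta$ with $\beta\neq\alpha$ have rank one. So all of them are proximal.

By Lemma \ref{le:mix}(3) there are $f_j=g_jt^{n_j}g_j'\in\Gamma$ with $g_j\to g$, $g_j'\to g'$ and $n_j\to\infty$. Since the required conditions are open, $f=f_j$ satisfies them for large $j$.
\end{proof}

\subsection{Definitions with a Bounded Error}
\begin{definition}
A function $\varphi:\Gamma^n\to[0,\infty)$ is \emph{coarsely definable} if for every $C$ the set $\{\varphi\leq C\}$ is contained in a definable set on which $\varphi$ is bounded.
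\end{definition}
This property depends only on the collection of sets on which $\varphi$ is bounded. It is preserved by taking the maximum of finitely many functions, by substituting group words for the variables, and by taking the infimum over a variable. (Use intersections, preimages and projections of definable sets, respectively.)

\begin{proposition}\label{prop:wall}
For every $\alpha\in\Delta$, the function $x\mapsto\alpha(\mu(x))$ is coarsely definable.
\end{proposition}
\begin{proof}
Let $\Omega_C$ be the closure in $\Omega$ of $\{x\in\Gamma:\alpha(\mu(x))\leq C\}$. Let $\Omega_\infty$ be the set of points with $\alpha$-coordinate of rank one. Both sets are compact. For $\bar x\in\Omega_C$, Lemma \ref{le:separate} and compactness of $\Omega_\infty$ give a finite set $\Phi\subset\Gamma$ with
\[
\bar x\in\bigcap_{f\in\Phi}f^{-1}\Ell_\alpha\qquad\mbox{and}\qquad \Omega_\infty\subseteq\bigcup_{f\in\Phi}f^{-1}\Prox.
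\]
Choose finitely many such sets $\Phi_1,\ldots,\Phi_n$ so that the corresponding intersections cover $\Omega_C$. With $R$ as in Lemma \ref{le:test}, put
\[
Y=\Big\{x\in\Gamma:\ \bigvee_{j=1}^n\ \bigwedge_{f\in\Phi_j}fx\notin R\Big\}.
\]
This definable set contains every $x$ with $\alpha(\mu(x))\leq C$. It is disjoint from the open neighborhood $\bigcap_j\bigcup_{f\in\Phi_j}f^{-1}\Prox$ of $\Omega_\infty$. By Lemma \ref{le:rankone}, the function $\alpha\circ\mu$ is bounded on $Y$.
\end{proof}

\section{Defining Equality of Lengths}

When $s=1$ we need to know the root system. By the arithmeticity theorem of Margulis and T. N. Venkataramana (see \cite[Chapter IX]{Mar} and \cite{Ven}), $\Gamma$ comes from an absolutely almost simple group over a global function field. This group is anisotropic because $\Gamma$ is cocompact. By a theorem of G. Harder \cite{Har}, every such anisotropic group is of absolute type $A$. So $\bG_1$ is of absolute type $A$, and its relative root system is $A_r$, $C_r$ or $BC_r$. We write it in the usual coordinates $e_1,e_2,\ldots$, taken modulo $\sum e_j$ in the case of $A_r$.

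\begin{notationassumptions}
\begin{itemize}
\item Let $\alpha$ be a fixed simple root of $\bG_1$. If $s=1$, assume $\alpha=e_1-e_2$.
\item Let $\varpi\in V_1$ satisfy $\alpha(\varpi)=1$ and $\beta(\varpi)=0$ for $\beta\in\Delta\setminus\{\alpha\}$. If $s=1$, then $\varpi=e_1$.
\item For $x\in\Gamma$ let $\nu(x)=\alpha(\mu(x))$ and $\theta(x)=\max_{\beta\in\Delta\setminus\{\alpha\}}\beta(\mu(x))$. On a set where $\theta$ is bounded we have $\mu(x)=\nu(x)\varpi+O(1)$.
\item Let $\delta(x,y)=\max(\theta(x),\theta(y),|\nu(x)-\nu(y)|)$.
\end{itemize}
\end{notationassumptions}

\begin{proposition}\label{prop:length}
The function $\delta$ is coarsely definable.
\end{proposition}
\begin{proof}
The functions $\nu$ and $\theta$ are coarsely definable by Proposition \ref{prop:wall}. In each of the two cases below we produce a coarsely definable function which is bounded on the same sets as $\delta$.

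\emph{The case of several factors.} The function $|x|_1=\dist(o_1,xo_1)$ is coarsely definable, by Proposition \ref{prop:wall} applied to the simple roots of $\bG_1$. Put
\[
\psi(x,y)=\inf_{f\in\Gamma}\max\big(\theta(x),\theta(y),|f|_1,|x^{-1}fy|_1\big).
\]
Let $\mu_1$ be the $V_1$-component of $\mu$. By Lemma \ref{le:lip} we have $\|\mu_1(x)-\mu_1(y)\|\leq|f|_1+|x^{-1}fy|_1$. So a bound on $\psi$ gives a bound on $\delta$.

In the other direction, (F3) provides $k\in G_1^+$ fixing $o_1$ with $\dist(xo_1,kyo_1)=\|\mu_1(x)-\mu_1(y)\|$. Since $s\geq2$, the projection of $\Gamma^+$ is dense in $G_1^+$. Hence some $f\in\Gamma$ agrees with $k$ on $o_1$ and $yo_1$. So a bound on $\delta$ gives a bound on $\psi$.

\emph{The case of one factor.} Put
\[
\psi(x,y)=\inf_{z\in\Gamma}\max\big(\theta(x),\theta(y),\theta(z^{-1}),\nu(z^{-1}x),\nu(z^{-1}y)\big).
\]
We have $|\alpha(w\varpi)|\leq1$ for all $w\in W$. Suppose all five terms are bounded. Applying both parts of Lemma \ref{le:lip} with $\ell=\alpha$ to the triangle $zo,o,xo$, we get
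\[
\nu(z^{-1})\leq\nu(x)+O(1)\qquad\mbox{and}\qquad\nu(x)\leq\nu(z^{-1})+O(1).
\]
The same holds for $y$. Thus a bound on $\psi$ gives a bound on $\delta$. For a fixed $N$, this remains true of the coarsely definable function
\[
\psi_N(x,y)=\inf\Big\{\max_{0\leq j<N}\psi(x_j,x_{j+1}):\ x_0=x,\ x_N=y,\ x_1,\ldots,x_{N-1}\in\Gamma\Big\}.
\]
We now choose $N$ so that the converse holds.

Let $\zeta=-e_3$ in type $A_r$, and let $\zeta=e_2$ in types $C_r$ and $BC_r$. In each case
\begin{equation}\label{eq:zeta}
\alpha(\zeta)\leq0,\qquad -\zeta\in W\varpi,\qquad \varpi-\zeta\in W(e_1+e_2).
\end{equation}
Each half-apartment in (F3) contains the ray $\R_{\geq0}\varpi$ or the ray $\R_{\geq0}\zeta$. So $K$ is generated by the compact symmetric set $H$ of its elements fixing at least one of these two rays pointwise. By Baire's theorem some power of $H$ has an interior point. By compactness, $K=H^N$ for some $N$.

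Suppose $\delta(x,y)\leq C$, and put $t=\nu(x)$. The points $xo$ and $yo$ are within bounded distance of $k(t\varpi)$ and $k'(t\varpi)$ for some $k,k'\in K$. Choose $k_0=k,k_1,\ldots,k_N=k'$ in $K$ with $k_j^{-1}k_{j+1}\in H$. Put $p_j=k_j(t\varpi)$ and $q_j=k_j(t\zeta)$. For each $j$ we have $p_j=p_{j+1}$ or $q_j=q_{j+1}$. In either case \eqref{eq:zeta} gives
\[
\mu(o,p_j)=\mu(q_j,o)=t\varpi,\qquad \mu(q_j,p_j)=\mu(q_j,p_{j+1})=t(e_1+e_2).
\]
Note that $\alpha(e_1+e_2)=0$. By cocompactness there are $x_j,z_j\in\Gamma$ with $x_jo$ and $z_jo$ within bounded distance of $p_j$ and $q_j$, and we may take $x_0=x$ and $x_N=y$. These elements bound $\psi_N(x,y)$ in terms of $C$.
\end{proof}

\section{Defining Arithmetic}

\subsection{Straight Products and a Separating Element}
So far $\calA$ and $o$ have been arbitrary. We now fix $g_0\in\Gamma\cap\Prox$ and take $\calA$ to be the apartment translated by $C(g_0)$, so that $C(g_0)\subseteq Z$. The map $\tau$ is injective on $C(g_0)\cap\Gamma_0$. Hence the definable set
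\[
A=\{c^d:c\in C(g_0)\}
\]
is a subgroup of $\Gamma_0$, mapped isomorphically by $\tau$ onto a subgroup of finite index in $\tau(Z)$.

\begin{notation}
\begin{itemize}
\item Let $a\in A$ be such that $\lambda=\tau(a)$ generates $\tau(A)\cap\R\varpi$ and is a positive multiple of $\varpi$.
\item Let $J$ be the pointwise stabilizer of $[a^{-1}o,ao]$ in $G^+$. It is compact and open in $G^+$.
\item For $n\geq1$, let $\Sigma_n$ be the set of $g\in G$ such that $[o,go]$ has length $n\|\lambda\|$, begins with $[o,ao]$ and ends with $[ga^{-1}o,go]$. Let $\Sigma=\Gamma\cap\bigcup_n\Sigma_n$.
\item Let $D\subseteq\Gamma^2$ be a definable set containing $\{\delta=0\}$ on which $\delta$ is bounded.
\item For $x\in\Gamma$ and $0\leq i\leq n$, let
\[
F(x,n,i)=\{y\in\Gamma:\ (y,a^i)\in D\ \land\ (y^{-1}x,a^{n-i})\in D\}.
\]
\end{itemize}
\end{notation}

We have $Ja^nJ\subseteq\Sigma_n$, and $\mu(g)=n\lambda$ for $g\in\Sigma_n$. If $g\in\Sigma_n$ and $g'\in\Sigma_{n'}$, then the path $[o,go]\cup g[o,g'o]$ coincides near $go$ with $g[a^{-1}o,ao]$. It is a local geodesic, and hence a geodesic. Therefore $\Sigma_n\Sigma_{n'}\subseteq\Sigma_{n+n'}$. In particular, if $x=x_1\cdots x_l$ with $x_j\in\Gamma\cap\Sigma_{n_j}$ and $n=\sum n_j$, then
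\begin{equation}\label{eq:prefix}
x_1\cdots x_j\in F(x,n,n_1+\cdots+n_j)\qquad\mbox{for }0\leq j\leq l.
\end{equation}
By Lemma \ref{le:thin} and discreteness of $\Gamma$, there is a finite set $B=B^{-1}\subset\Gamma$ containing $1$ such that
\begin{equation}\label{eq:B}
\mu(x)=n\lambda\ \mbox{ and }\ y,y'\in F(x,n,i)\quad\Longrightarrow\quad y'\in yB.
\end{equation}

\begin{lemma}\label{le:marker}
There exist $m\geq1$ and $b\in\Gamma\cap\Sigma_m$ such that
\begin{enumerate}
\item $b\notin Ba^mB$, and
\item $hb\notin bB$ for all $h\in B\setminus\{1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L=L_\alpha$. By Lemma \ref{le:faithful} and Zariski density there is $u\in J$ such that $uL\notin BL$ and $huL\neq uL$ for all $h\in B\setminus\{1\}$. By Lemma \ref{le:mix}(3) there are $b_j=u_ja^{m_j}u_j'\in\Gamma$ with $u_j,u_j'\in J$, $u_j\to u$, $u_j'\to1$ and $m_j\to\infty$. In $\PP(\End E_\alpha)$, the elements $a^{m_j}$ converge to an operator with image $L$, and the elements $b_j$ converge to an operator with image $uL$.

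Fix $h,h'\in B$. If $b_j=ha^{m_j}h'$ for infinitely many $j$, then $uL=hL$. If $hb_j=b_jh'$ for infinitely many $j$, then $huL=uL$, and so $h=1$. Thus we can take $b=b_j$ for large $j$.
\end{proof}
We fix $m$ and $b$ as in the lemma.

\subsection{Addition and Multiplication}
\begin{lemma}\label{le:N}
The set $\{a^n:n\geq0\}$ is definable.
\end{lemma}
\begin{proof}
Let $Q=\{c\in A:\theta(c)=0\}$. On $A$ the non-zero values of $\theta$ are bounded below, and $\theta(c^j)=j\theta(c)$ for $j\geq1$. Take a definable set $Y\supseteq\{\theta=0\}$ on which $\theta$ is bounded. For a large fixed $j$ we have $Q=\{c\in A:c^j\in Y\}$, so $Q$ is definable.

An element $c\in A$ is in $Q$ exactly when $\tau(c)$ lies on one of the rays $\R_{\geq0}w\varpi$, $w\in W$. If such a ray is not parallel to $\lambda$, then its translate by $\lambda$ meets the union of these rays in finitely many points. So $Q\cap Qa^{-1}$ differs from $Q\cap\langle a\rangle$ by a finite set, and $Q\cap\langle a\rangle$ is definable. If $-\varpi\notin W\varpi$, this is the required set.

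Suppose $-\varpi\in W\varpi$. Then $\langle a\rangle$ is definable, and $\mu(x^{-1})=\mu(x)$ whenever $\theta(x)=0$. Consider the condition
\[
(b^{-1}a^n,a^{n-m})\in D
\]
on the element $a^n$. It holds for $n\leq0$, because $a^{-n}b\in\Sigma_{m-n}$. It fails for $n\geq m$, since otherwise both $b$ and $a^m$ would lie in $F(a^n,n,m)$, contrary to \eqref{eq:B} and Lemma \ref{le:marker}(1). Changing a finite set, we obtain the required definition.
\end{proof}

From now on we identify $n\in\N$ with $a^n$. Addition is then given by the group law, and the relation $y\in F(x,n,i)$ is definable in all four variables.

\begin{proposition}\label{prop:arith}
Multiplication on $\N$ is definable.
\end{proposition}
\begin{proof}
For $x\in\Gamma$ and $n\in\N$, consider the finite set
\[
I(x,n)=\{j<n:\ \exists y\in F(x,mn,mj)\ \ yb\in F(x,mn,m(j+1))\}.
\]
We claim that every subset $I$ of $\{0,\ldots,n-1\}$ has this form. Put $x_j=b$ for $j\in I$ and $x_j=a^m$ for $j\notin I$. Let $y_j=x_0\cdots x_{j-1}$ and $x=y_n$. By \eqref{eq:prefix} we have $y_j\in F(x,mn,mj)$, and so $I\subseteq I(x,n)$. Conversely, let $y$ witness $j\in I(x,n)$. By \eqref{eq:B} we have $y\in y_jB$ and $yb\in y_{j+1}B$. Hence $b\in Bx_jB$, and $j\in I$ by Lemma \ref{le:marker}(1).

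Thus we can quantify over the finite subsets of $\N$. A positive integer $i$ divides $n$ if and only if some finite set contains $n$ and contains $j-i$ for each of its non-zero members $j$. Multiplication is definable from addition and divisibility (see \cite{Rob}): the least common multiple of $n$ and $n+1$ is $n^2+n$, and $2nn'=(n+n')^2-n^2-n'^2$.
\end{proof}

\section{Defining the Values of Words}

\begin{definition}
A subset $Y\subseteq\Gamma$ is \emph{codable} if there is a definable function $\phi:\Gamma^e\times\N\to\Gamma$ such that every finite sequence in $Y$ has the form $\phi(c,1),\ldots,\phi(c,l)$ for some $c\in\Gamma^e$. The set $Y$ itself need not be definable.
\end{definition}
Finite sets are codable, by Proposition \ref{prop:arith} and G\"odel coding. Subsets of codable sets are codable. If $Y$ and $Y'$ are codable, so is $YY'$.

\begin{proposition}\label{prop:code}
The set $\Sigma$ is codable.
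\end{proposition}
\begin{proof}
Given $x_1,\ldots,x_l\in\Sigma$, let
\[
x=b\,x_1\,b\,x_2\cdots b\,x_l\,b,\qquad y_0=1,\qquad y_j=y_{j-1}bx_j\quad(1\leq j\leq l).
\]
Write $\mu(x)=n\lambda$ and $\mu(y_j)=i_j\lambda$. By \eqref{eq:prefix}, the element $y=y_j$ satisfies
\begin{equation}\label{eq:unique}
y\in F(x,n,i_j)\ \land\ yb\in F(x,n,i_j+m).
\end{equation}
It is the only solution. Indeed, for any solution \eqref{eq:B} gives $y=y_jh$ with $h\in B$, and $yb\in y_jbB$. Then $hb\in bB$, and $h=1$ by Lemma \ref{le:marker}(2).

Let $c$ consist of $x$, $n$ and a G\"odel code of $(i_0,\ldots,i_l)$. Formula \eqref{eq:unique} defines $y_j$ from $c$ and $j$, and we put $\phi(c,j)=(y_{j-1}b)^{-1}y_j=x_j$. For arguments at which this recipe does not produce a unique element, we put $\phi(c,j)=1$.
\end{proof}

Let $\Lambda$ be the subgroup of $\Gamma$ fixing $o_2,\ldots,o_s$. If $s=1$, then $\Lambda=\Gamma$. It is the intersection of $\Gamma$ with the product of $G_1$ and a compact open subgroup of $\prod_{i\geq2}G_i$. So $\Lambda$ acts properly and cocompactly on $X_1$, is finitely generated, and is commensurable with each of its conjugates in $\Gamma$.

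\begin{lemma}\label{le:Lambda}
The group $\Lambda$ is codable.
\end{lemma}
\begin{proof}
Let $W=\{w_1,\ldots,w_N\}$. It is enough to find a finite set $B'\subset\Gamma$ with $\Lambda\subseteq(B'\Sigma)^NB'$.

The set $\Gamma^+\backslash G^+/J$ is finite. So by Lemma \ref{le:mix}(3) there is a single $e\geq1$ such that
\begin{equation}\label{eq:uniform}
\Gamma\cap gJa^eJg'^{-1}\neq\emptyset\qquad\mbox{for all }g,g'\in G^+.
\end{equation}

Let $x\in\Lambda$. Then $xo=k(v)$ with $k\in K^+$ and $v\in V_1$. The vectors $w_j\lambda$ span $V_1$ and add up to zero. Hence there are positive integers $n_j$ with $\|v-\sum_j n_jw_j\lambda\|\leq N\|\lambda\|$. Choose $\dot w_j\in K^+$ inducing $w_j$, and put
\[
c_j=\dot w_ja^{n_j}\dot w_j^{-1},\qquad g_j=kc_1\cdots c_{j-1}\dot w_j\in G^+.
\]
The element $c_j$ translates $\calA$ by $n_jw_j\lambda$. Thus $g_1o=o$ and $g_ja^{n_j}o=g_{j+1}o$, while $g_Na^{n_N}o$ is within $N\|\lambda\|$ of $xo$.

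By \eqref{eq:uniform} there are $\gamma_j,\gamma_j'\in\Gamma$ with
\[
\gamma_j^{-1}\in Ja^eJg_j^{-1},\qquad \gamma_j'\in g_ja^{n_j}Ja^eJ.
\]
Then $\gamma_j^{-1}\gamma_j'\in\Gamma\cap\Sigma_e\Sigma_{n_j}\Sigma_e\subseteq\Sigma$. The points $\gamma_jo$ and $\gamma_j'o$ are at distance $e\|\lambda\|$ from $g_jo$ and $g_ja^{n_j}o$, respectively. So the elements $\gamma_1$, $\gamma_j'^{-1}\gamma_{j+1}$ and $\gamma_N'^{-1}x$ move $o$ by at most $(2e+N)\|\lambda\|$. They lie in a finite set $B'$ independent of $x$, and
\[
x=\gamma_1(\gamma_1^{-1}\gamma_1')(\gamma_1'^{-1}\gamma_2)\cdots(\gamma_N^{-1}\gamma_N')(\gamma_N'^{-1}x)\in(B'\Sigma)^NB'.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
Under Notation and Assumptions \ref{not:main}, the group $\Gamma$ is bi-interpretable with the ring $\Z$.
\end{theorem}
\begin{proof}
We may replace $\Z$ by $(\N,+,\cdot)$. Fix a finite symmetric generating set of $\Gamma$ containing one for $\Lambda$. Identify words in these generators with their G\"odel numbers, and let $\bar w\in\Gamma$ be the value of the word $w$. Since $\Gamma$ is finitely presented, the relation $\bar w=\bar w'$ is recursively enumerable. So words modulo this relation give an interpretation of $\Gamma$ in $\N$. Lemma \ref{le:N} and Proposition \ref{prop:arith} give an interpretation of $\N$ in $\Gamma$.

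The resulting copy of $\N$ inside $\N$ is identified with $\N$ by the computable map sending $n$ to a word for $a^n$. The resulting copy of $\Gamma$ inside $\Gamma$ is identified with $\Gamma$ by $w\mapsto\bar w$. It remains to show that this last map is definable in $\Gamma$.

First let $u=u_1\cdots u_l$ be a word in the generators of $\Lambda$, and let $\phi$ code $\Lambda$. Then $y=\bar u$ if and only if
\[
\exists c\ \big(\phi(c,1)=1\ \land\ \phi(c,l+1)=y\ \land\ \forall j\in[1,l]\ \ \phi(c,j+1)=\phi(c,j)\bar u_j\big).
\]
So the map is definable on these words.

Now let $w$ be any word. Consider the following statement about $w$ and $g\in\Gamma$:
\begin{quote}
for all words $u,u'$ in the generators of $\Lambda$ such that $wuw^{-1}$ and $u'$ have the same value, we have $g\bar ug^{-1}=\bar u'$.
\end{quote}
It is first-order, because its hypothesis is an arithmetical condition on $w,u,u'$. It holds for $g=\bar w$. Suppose it holds for $g$. Then $h=\bar w^{-1}g$ commutes with $\Lambda\cap\bar w^{-1}\Lambda\bar w$, which acts cocompactly on $X_1$. So $h$ has bounded displacement on $X_1$ and fixes the boundary of $X_1$ pointwise. Its first coordinate therefore lies in every minimal parabolic subgroup of $G_1$, and fixes $\calF_\alpha$ pointwise. By Lemma \ref{le:faithful} we get $h=1$. Thus the statement defines the relation $g=\bar w$.
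\end{proof}

\begin{corollary}\label{cor:logic}
Let $\Gamma$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item The first-order theory of $\Gamma$ in the language of groups is undecidable.
\item A subset of $\Gamma^n$ is definable if and only if the set of tuples of words representing its elements is arithmetical. In particular every finitely generated subgroup is definable.
\item There is a sentence, true in $\Gamma$, such that every finitely generated group satisfying it is isomorphic to $\Gamma$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), consider the values of the parameters for which our formulas define a model of Robinson's finitely axiomatized arithmetic. They form a non-empty set definable without parameters. The sentences true in all of these models form a consistent extension of Robinson's arithmetic, which is undecidable by \cite{TMR}. A decision procedure for $\Gamma$ would decide this extension. Part (2) follows from the definability of $w\mapsto\bar w$. Part (3) holds for every finitely generated group bi-interpretable with $\Z$, by a result of A. Khelif (see \cite[Lemme 1]{Kh}).
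\end{proof}

The condition on the rank cannot be dropped. For $r=1$ a torsion-free cocompact lattice is a non-abelian free group, and (3) fails for it by \cite{Sela} and \cite{KM}.

\begin{corollary}\label{cor:arith}
Let $\mathbf H$ be a simply connected, absolutely almost simple, anisotropic group over a global function field $k$. Let $\calS$ be a finite set of places with $\sum_{v\in\calS}\operatorname{rank}_{k_v}\mathbf H\geq2$. Then every $\calS$-arithmetic subgroup of $\mathbf H(k)$ is, modulo its center, bi-interpretable with $\Z$.
\end{corollary}
\begin{proof}
Map the subgroup to $\prod_v\mathbf H^{\mathrm{ad}}(k_v)$, where $v$ runs over the places of $\calS$ at which $\mathbf H$ is isotropic. The kernel is the center. The image is a cocompact lattice by reduction theory (see \cite[I.3.2]{Mar}). It is irreducible because it projects injectively to each factor. Theorem \ref{thm:main} now applies.
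\end{proof}

\end{document}
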